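\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{proposition*}{Proposition}
\newtheorem*{lemma*}{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CS}{\mathcal S}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CP}{\mathcal P}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CA}{\mathcal A}
\newcommand{\sF}{\mathsf F}
\newcommand{\sh}{\mathsf h}
\newcommand{\te}{\theta}
\newcommand{\lm}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title[Circuits for Jack polynomials]{Quantum circuits for Jack polynomials and the Calogero--Sutherland model}
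\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the expansion of a symmetric function of $n$ variables in Jack polynomials. For every positive value of the parameter we realize it by a quantum circuit of size polynomial in $n$ and in the logarithms of the degree and of the inverse error. We show that the Calogero--Sutherland and Calogero--Moser systems can be exponentially fast-forwarded at every coupling. The circuits come from a factorization of the symmetric Dunkl transform into changes of variables and one-dimensional unitary transforms.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Transforms and fast-forwarding}
The Fourier transform on $N$ points has a quantum circuit of size polynomial in $\log N$, and one would like to know which other eigenfunction expansions have this property. There is a parallel question about dynamics. The cost of simulating $e^{-itH}$ is in general at least linear in $t\|H\|$ (see \cite{BACS}). If $H$ has known eigenvalues and its eigenbasis is produced by a small circuit, the cost is polynomial in $\log (t\|H\|)$. Y.~Atia and D.~Aharonov \cite{AA} call this {\it exponential fast-forwarding}, and they ask which physical systems allow it. The physical examples in \cite{AA} and \cite{GSS} are, in essence, commuting, quadratic, or made of small blocks. F.~Verstraete, J.~I.~Cirac and J.~I.~Latorre \cite{VCL} diagonalized free fermion chains by circuits and raised the problem of doing so for other integrable models. The circuits obtained from the algebraic Bethe ansatz in \cite{So} have in general a size exponential in the number of particles.

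For special functions there has been much recent progress. S.~Jain, V.~Iyer, R.~Somma, N.~Bao and S.~Jordan \cite{J} constructed an efficient Hermite transform by fast-forwarding the harmonic oscillator. Further families of the Askey scheme were treated in \cite{PSHC}, and the Hahn and Jacobi transforms left open there were obtained in \cite{H1}, \cite{H2}, \cite{U}. Circuits attached to representations of unitary groups are given in \cite{IJJS} and \cite{U}. These transforms either involve one variable or come from a Lie group.

In this paper we settle both questions for the basic family in many variables, the Jack polynomials. They describe the eigenfunctions of the Calogero--Sutherland model, and depend on a coupling constant $\te>0$. For $\te=1$ the model consists of free fermions, and for $\te=\frac12$ and $\te=2$ it is a reduction of the free motion on a symmetric space. For general $\te$ no such description is available, and we know of no earlier efficient circuit.

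\subsection{The results}
Put $\Delta(y)=\prod_{i<j}(y_i-y_j)$ and
\[
C_n=\{y_1>\dots>y_n\},\qquad A_n=\{\tfrac12>u_1>\dots>u_n>-\tfrac12\}.
\]
The Calogero--Sutherland and Calogero--Moser Hamiltonians are the operators
\begin{align*}
H_S&=-\sum_j\partial_{u_j}^2+\sum_{i<j}\frac{2\pi^2\te(\te-1)}{\sin^2\pi(u_i-u_j)}&&\text{on } L^2(A_n),\\
H_M&=-\sum_j\partial_{y_j}^2+\sum_{i<j}\frac{2\te(\te-1)}{(y_i-y_j)^2}&&\text{on } L^2(C_n).
\end{align*}
We use the customary self-adjoint realizations, in which wave functions vanish to order $\te$ at collisions (see Appendix \ref{facts}). Let $x_j=e^{2\pi iu_j}$. To a {\it signature} $\lm=(\lm_1\ge\dots\ge\lm_n)\in\Z^n$ corresponds a Jack polynomial $P_\lm(x)$, and the functions
\[
\Psi_\lm=\Psi^\te_\lm=c_\lm\,|\Delta(x)|^\te P_\lm(x),\qquad c_\lm>0,
\]
form an orthonormal basis of eigenfunctions of $H_S$.

We store functions in qubits in the usual way. Let $\CS_L$ be the space of functions on $\R^d$ that vanish outside $[-2^{L-1},2^{L-1})^d$ and are constant on the dyadic cubes of side $2^{-L}$. The normalized indicators $|Q\rangle$ of these cubes are the computational basis of $2dL$ qubits. We write $\CS_L(\Omega)$ for the subspace of functions vanishing almost everywhere outside $\Omega$.

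\begin{definition}
Let $U$ be a linear map from a subspace of an input register to $L^2(\R^d)$. A circuit {\it realizes $U$ with error $\eps$} if it sends every $\phi\otimes|0\rangle$, with $\phi$ in this subspace, to a vector within $\eps\|\phi\|$ of $U\phi\otimes|0\rangle$. Here the output register is some $\CS_{L'}$, and $|0\rangle$ is the state of the work qubits.
\end{definition}

Circuits consist of one-qubit and two-qubit gates. Those below are produced in classical polynomial time from the binary digits of the parameters.

\subsubsection{The Jack transform}\label{thm-jack}
\begin{theorem*}
The map $|\lm\rangle\mapsto\Psi_\lm$, defined on the span of the signatures with all $|\lm_j|\le N$, is realized with error $\eps$ by a circuit of size polynomial in $n$, $\te$, $\te^{-1}$, $\log N$ and $\log(1/\eps)$.
\end{theorem*}

\subsubsection{Fast-forwarding}\label{thm-ff}
\begin{theorem*}
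The operator $e^{-itH_S}$ on $\CS_L(A_n)$ and the operator $e^{-itH_M}$ on $\CS_L(C_n)$ are realized with error $\eps$ by circuits of size polynomial in $n$, $\te$, $\te^{-1}$, $L$, $\log(2+|t|)$ and $\log(1/\eps)$.
\end{theorem*}

Thus the time, the momenta and the inverse error may all be exponential in the number of particles. We treat only particles without spin, and we do not try to optimize the polynomials.

\subsection{The construction}
The main task is to read $\lm$ from the state $\Psi_\lm$ without disturbing it. This is done in two steps, each based on an exact identity between operators.

\subsection{Flat step}
The operator $H_M$ is diagonalized by the symmetric Dunkl transform $\sF$. For $\te=\frac12$ and $\te=1$ this is the Fourier transform of invariant functions of a real symmetric or a Hermitian matrix, and it can be computed one row of the matrix at a time. We show that this computation makes sense for every $\te$, although there are no matrices.

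Namely, we attach a positive weight $r_i$ to each particle $y_i$. Removing a row then becomes one step in the continued fraction of $\sum r_i/(z-y_i)$, and the Fourier transform in an off-diagonal entry becomes a Hankel transform of order $\te-1$. As a result $\sF$ is a product of changes of variables, $n$ Fourier transforms and $n(n-1)/2$ Hankel transforms, the last two kinds in one variable (Theorem \ref{thm-fact}). Recursive integral formulas for the kernel of $\sF$ are well known (see \cite{GK}). What matters here is that every factor is {\it unitary}, so that the costs of the factors add up.

\subsection{Periodic step}
The Cayley transform $y_j=\tan\pi u_j$ does not carry $H_S$ to $H_M$. Nevertheless, it relates certain spectral projections of the two systems. We prove that, after a twist by a character depending on $k$, it identifies the condition $\lm_k\ge0$ with the condition that the $k$-th largest momentum of the Calogero--Moser system is positive (Theorem \ref{thm-sign}). Multiplication by $(x_1\cdots x_n)^{-m}$ subtracts $m$ from all parts of $\lm$. Hence the Dunkl transform decides whether $\lm_k\ge m$, and a binary search finds $\lm$.

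This is enough for fast-forwarding. To obtain the Jack transform we follow the plan used for the Hermite transform in \cite{J}: prepare $\Psi_\lm$ next to $|\lm\rangle$, and then erase $|\lm\rangle$. We prepare $\Psi_\lm$ by moving the coupling from $1$ to $\te$, in the manner of adiabatic state generation \cite{AT}. The triangularity of Jack polynomials shows that this path has length polynomial in $\log N$.

\subsection{Structure of the paper}
Section \ref{sect-circ} contains the elementary operations on step functions. In Section \ref{sect-dunkl} we factor the Dunkl transform and turn the factorization into a circuit. In Section \ref{sect-jack} we compare the two systems and prove the theorems stated above. The known facts that we use are listed in Appendix \ref{facts}.

\subsubsection{Notations}
We put $\nu=1+\te(n-1)$ and assume $N\ge2$, $\eps<\frac12$, $d\le 2n$. By $\poly(X)$ we denote a quantity bounded by a fixed polynomial in $X$ {\it and in} $n,\te,\te^{-1},\log(1/\eps)$. It may change from line to line. In particular, errors of size $2^{O(n^2)}\eps$ are as good as $\eps$. A space $L^2(\Omega,w\,dz)$ is identified with a subspace of $L^2(\R^d)$ by multiplication by $w^{1/2}$ and extension by zero. Functions on $C_n$ and $A_n$ are also viewed as symmetric functions on $\R^n$ and on the torus. The Fourier transform on $L^2(\R)$ with kernel $(2\pi)^{-1/2}e^{-is\xi}$ is denoted by $F$.

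\section{Step functions and circuits}\label{sect-circ}

\subsection{Refinement}\label{refine}
The inclusion $\CS_L\subset\CS_{L+1}$ is realized exactly, by a sign extension and a Hadamard gate in each variable. We use it without comment.

Let $\Omega$ be $C_n$ or $A_n$. The cubes of $\CS_{L_1}$ that are cut by the boundary of $\Omega$ fill at most the fraction $n^22^{L-L_1}$ of any cube of $\CS_L$. Hence a unit vector of $\CS_L$ that is within $\eps$ of $L^2(\Omega)$ is within $2\eps$ of $\CS_{L_1}(\Omega)$, for some $L_1=\poly(L)$. A circuit is unitary, so it does not increase an error in its input. We can therefore compose circuits that realize isometries between these spaces.

\subsection{Elementary operations}\label{prop-elem}
A diffeomorphism $G$ between open subsets of $\R^d$ defines the unitary map $U_G\phi=(\phi\circ G^{-1})\,|\det DG^{-1}|^{1/2}$. We call a function {\it computable} if it can be evaluated to $p$ binary digits in time $\poly(L,b,p)$.

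\begin{definition}
The map $G$ is {\it $b$-tame} on a set $K$ if $G$ and $G^{-1}$ are defined on the $2^{-b}$-neighborhoods of $K$ and of $G(K)$ respectively, are computable there, and are bounded there by $2^b$ together with their first and second derivatives.
\end{definition}

\begin{proposition*}
The following operators are realized with error $\eps$ by circuits of size $\poly(L,b)$ with output in $\CS_{L'}$.
\begin{enumerate}
\item Multiplication of $\CS_L$ by $e^{i\varphi}$, where $\varphi$ is real and computable and $|\nabla\varphi|\le2^b$ on $[-2^{L-1},2^{L-1}]^d$. Here $L'\le\max(L,b+\poly(1))$, and $\varphi$ may depend on the contents of another register.
\item The Fourier transform with kernel $e^{-2\pi is\xi}$ in one of the variables, on $\CS_L$. Here $L'\le L+\poly(1)$.
\item The operator $U_G$ on the span of the cubes of $\CS_L$ that meet $K$, provided that $G$ is $b$-tame on $K$ and $L$ exceeds a suitable $\poly(b)$. Here $L'\le L+\poly(b)$.
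\end{enumerate}
\end{proposition*}

We will compose $O(n^2)$ such operations, so it is important that $L$ grows only by addition.

\subsection{Step functions and eigenfunctions}\label{prop-approx}
Let $\CJ_N=\CJ_N^\te$ be the span of the $\Psi_\lm$ with all $|\lm_j|\le N$, and let $\pr_L$ be the orthogonal projection onto $\CS_L(A_n)$.

\begin{proposition*}\
\begin{enumerate}
\item There is $N=2^{\poly(L)}$ such that every unit vector of $\CS_L(A_n)$ is within $\eps$ of $\CJ_N$, and every unit vector of $\CS_L(C_n)$ is within $\eps$ of a function $\Delta(y)^\te e^{-|y|^2/2}f(y)$ with $f$ a symmetric polynomial of degree at most $N$.
\item Every unit vector $\Psi\in\CJ_N$ satisfies $\|\Psi\|_\infty\le2^{\poly(\log N)}$. Moreover, $\|\Psi-\pr_L\Psi\|\le\eps$ once $L$ exceeds a suitable $\poly(\log N)$.
\end{enumerate}
\end{proposition*}

\subsection{Proofs}

\subsubsection{Proof of Proposition \ref{prop-elem}}
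(1) Refine until $\varphi$ varies by less than $\eps$ on each cube. Compute its value at a corner, apply the phase, and undo the computation.

(2) We may take $d=1$ and $\|\phi\|=1$. Put $h=2^{-L'}$, $I=[-\frac1{2h},\frac1{2h})$ and $p(\xi)=h\sum_j\phi(jh)e^{-2\pi ijh\xi}$. In $L^2(I)$ we have $\|p\|=1$ and $\|p'\|\le\pi2^L$. The centered quantum Fourier transform of order $2^{2L'}$ produces the step function with the values $p(kh)$, and this is within $\pi2^Lh$ of $p\cdot1_I$. The exact transform is
\[
\hat\phi(\xi)=p(\xi)\,\frac{1-e^{-2\pi ih\xi}}{2\pi ih\xi}.
\]
The same formula with $h=2^{-L}$ gives $\int_{|\xi|>R}|\hat\phi|^2=O(2^L/R)$ for $R\ge 2^L$. Take $R=2^L\eps^{-2}$ and $h\le\eps^2/R$. On $|\xi|\le R$ we then have $\hat\phi=p\,(1+O(\eps^2))$. Since $\hat\phi$ and $p\cdot1_I$ are unit vectors, they are within $O(\eps)$ of each other.

(3) We call the cubes of $\CS_{L'}$ {\it cells}, and put $\eta=\eps^2/d$. Fix a deterministic algorithm that evaluates $G^{-1}$ at the center of a cell to within $2^{-L'}$. For a cube $Q$ that meets $K$, let $Q'$ be the union of those cells in the $2^{-b}$-neighborhood of $G(K)$ for which the result lies in $Q$. The sets $Q'$ are disjoint.

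Let $z$ be the center of $Q$, let $M$ be a close rational approximation to $DG(z)$ found from difference quotients, and put $\Pi=G(z)+M(Q-z)$. Suppose that $L$ and $L'-L$ exceed a suitable $\poly(b)$. By Taylor's formula for $G$ and $G^{-1}$, both $G(Q)$ and $Q'$ lie between the dilates of $\Pi$ about its center by the factors $1\pm\eta$. Also the Jacobian of $G$ is constant on $Q$ up to a factor $1\pm\eta$. Hence $U_G|Q\rangle$ and the normalized indicators $|Q'\rangle$, $|\Pi\rangle$ are within $O(\eps)$ of one another.

Gaussian elimination with complete pivoting writes $M=M_1M_2$. Here $M_2$ is diagonal, $M_1$ is a product of permutations of coordinates and of $O(d^2)$ shears, and the entries of these matrices and of $M_2^{-1}$ are at most $2^{\poly(b)}$. A shear, rounded to the grid, is a permutation of cells. Given $Q$, prepare the uniform superposition of the cells in the box $M_2(Q-z)$. Then apply the rounded factors of $M_1$ and the rounded translation by $G(z)$. For large enough $L'-L=\poly(b)$, the resulting cells lie in the dilate of $\Pi$ by $1+\eta$ and have total volume $(1+O(d\eta))\operatorname{vol}\Pi$. So their superposition is within $O(\eps)$ of $|Q'\rangle$.

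We have realized $|Q\rangle\mapsto|Q\rangle\otimes|Q'\rangle$ with error $O(\eps)$, because the errors for different $Q$ are orthogonal. On $|Q\rangle\otimes|Q'\rangle$ the first register is erased by running the algorithm for $G^{-1}$ on the second. Finally, each point lies in at most two of the sets $Q'\cup G(Q)$. Therefore the map $|Q\rangle\mapsto|Q'\rangle-U_G|Q\rangle$ has operator norm $O(\eps)$. \qed

\subsubsection{Proof of Proposition \ref{prop-approx}}
(1) Let $H$ be $H_S$ or $H_M+|y|^2$. In the given vector $\phi$, replace the indicator of each cube by a translate of one smooth function supported inside the cube. We can do this so that the new vector $\phi_1$ is within $\eps/2$ of $\phi$, stays at distance $2^{-\poly(L)}$ from the boundary, and has $\|H\phi_1\|\le2^{\poly(L)}$. If $\Psi$ is an eigenfunction with eigenvalue $E$, integration by parts gives $\langle\Psi,H\phi_1\rangle=E\langle\Psi,\phi_1\rangle$. So the part of $\phi_1$ with eigenvalues above $E_0$ has norm at most $\|H\phi_1\|/E_0$. The eigenfunctions and eigenvalues are described in Appendix \ref{facts}, and the claim follows.

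(2) We have $\Psi=|\Delta(x)|^\te f$, where $f$ is a symmetric trigonometric polynomial of degree at most $N$ in each variable. By Bernstein's inequality $|\partial_{u_j}f|\le2\pi N\|f\|_\infty$. Hence $|f|\ge\frac12\|f\|_\infty$ on some cube of side $1/(2\pi nN)$ in the torus. On at least half of this cube all $|x_i-x_j|$ exceed $c/(n^3N)$, with an absolute $c>0$. The integral of $|\Delta|^{2\te}|f|^2$ over the torus is $n!$, so $\|f\|_\infty\le2^{\poly(\log N)}$. It follows that on $A_n$ the function $\Psi$ is bounded and H\"older of exponent $\min(1,\te)$, with constants $2^{\poly(\log N)}$. The cubes cut by the boundary have total volume at most $n^22^{-L}$. This gives the last assertion. \qed

\section{The Dunkl transform}\label{sect-dunkl}

\subsection{Particles with weights}\label{prop-cf}
Let $X_m=C_m\times\R_+^m$, with coordinates $(y,r)$ and with the measure
\[
d\mu_m=\Delta(y)^{2\te}\prod_ir_i^{\te-1}\,dy\,dr .
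\]
The space $X_0$ is a point. We consider the relation between rational functions of $z$
\begin{equation}\label{cf}
\sum_{i=1}^m\frac{r_i}{z-y_i}=\rho\,\Big(z-a-\sum_{j=1}^{m-1}\frac{r'_j}{z-y'_j}\Big)^{-1}.
\end{equation}
The following is known from the theory of Selberg integrals and of $\beta$-ensembles (see \cite{An}, \cite{DE}, \cite{FR}). We recall the proof below.

\begin{proposition*}
The relation \eqref{cf} defines a diffeomorphism
\[
X_m\to\R_+\times\R\times X_{m-1},\qquad (y,r)\mapsto(\rho,a,y',r').
\]
\begin{enumerate}
\item We have $\rho=\sum r_i$, $\rho a=\sum r_iy_i$ and $y_1>y'_1>y_2>\dots>y'_{m-1}>y_m$. For fixed $y',r'$, each $y_i$ increases with $a$.
\item We have $d\mu_m=\rho^{m\te-1}d\rho\,da\,d\mu_{m-1}$ and
\begin{equation}\label{ident}
\begin{gathered}
\Delta(y)^2\prod r_i=\rho^m\Delta(y')^2\prod r'_j,\\
|y|^2=a^2+2\sum r'_j+|y'|^2 .
\end{gathered}
\end{equation}
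\end{enumerate}
\end{proposition*}

Hence $L^2(X_m)=L^2(\R_+,\rho^{m\te-1}d\rho)\otimes L^2(\R)\otimes L^2(X_{m-1})$.

\subsection{The factorization}\label{thm-fact}
The substitution $r=e^s$ identifies $L^2(\R_+,r^{\te-1}dr)$ with $L^2(\R)$, by $f\mapsto e^{\te s/2}f(e^s)$. In these terms the Hankel transform of order $\te-1$ is the unitary operator
\begin{equation}\label{hankel}
\sh=F\circ\frac{\Gamma(\te/2+i\xi)}{\Gamma(\te/2-i\xi)}\circ F ,
\end{equation}
and we take this as its definition. Let $\CH_m$ be the operator on $L^2(X_m)$ that applies $\sh$ in each of $r_1,\dots,r_m$ and leaves $y$ alone. We define unitary operators $\CF_m$ on $L^2(X_m)$ by
\begin{equation}\label{rec}
\CF_0=1,\qquad\CF_m=1\otimes F\otimes(\CF_{m-1}\CH_{m-1}).
\end{equation}
Let $\iota:L^2(C_n,\Delta^{2\te}dy)\to L^2(X_n)$ be the isometry $\iota\phi=\mathrm{const}\cdot\phi(y)\,e^{-r_1-\dots-r_n}$.

\begin{theorem*}
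For every $\te>0$ we have $\CF_n\circ\iota=\iota\circ\sF$.
\end{theorem*}

\begin{remarks}
1. The weights are thus an auxiliary register. They start in a product state, become entangled with the particles, and return to the same state. As an operator between spaces with Lebesgue measure, $\CF_n$ depends on $\te$ only through the phase in \eqref{hankel}.

2. The idea of computing as if matrices over a ``field of dimension $2\te$'' existed is familiar in random matrix theory (see \cite{E}). The operator $D_m$ in our proof generates the motion of eigenvalues and eigenvectors under Dyson's Brownian motion, as in \cite{BY}. See also \cite{ANM} for the motion of consecutive minors.
\end{remarks}

\subsection{The circuit}\label{thm-dunkl}
\begin{theorem*}
The operator $\sF$ on $\CS_L(C_n)$ is realized with error $\eps$ by a circuit of size $\poly(L)$.
\end{theorem*}

\subsection{Proofs}

\subsubsection{Proof of Proposition \ref{prop-cf}}
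The left side of \eqref{cf} decreases between its poles. So it equals $\rho\chi_1/\chi$, where $\chi=\prod(z-y_i)$ and $\chi_1=\prod(z-y'_j)$ have interlacing roots. Partial fractions for $\chi_1/\chi$ and $\chi/\chi_1$ give \eqref{cf} with
\begin{equation}\label{res}
r_i=\rho\,\frac{\chi_1(y_i)}{\chi'(y_i)},\qquad r'_j=-\frac{\chi(y'_j)}{\chi_1'(y'_j)}>0,\qquad a=\sum y_i-\sum y'_j .
\end{equation}
Conversely, the $y_i$ are the solutions of $z-\sum r'_j/(z-y'_j)=a$, and the left side increases between its poles. This gives the inverse map and the monotonicity. The formulas for $\rho$, $\rho a$ and $|y|^2$ are read from the expansions of \eqref{cf} and of $\log(\chi/\chi_1)$ at infinity.

Put $w_i=r_i/\rho$ and $R=\prod_{i,j}|y_i-y'_j|$. By \eqref{res}, $\prod w_i=R/\Delta(y)^2$ and $\prod r'_j=R/\Delta(y')^2$. This proves the first identity in \eqref{ident}. For fixed $y$, the numbers $w_1,\dots,w_{m-1}$ are affine functions of the coefficients of $\chi_1$, with determinant $\pm1/\Delta(y)$. Hence $dw=\Delta(y')\Delta(y)^{-1}dy'$. In the same way $da\,dr'=\Delta(y)\Delta(y')^{-1}dy$ for fixed $y'$. So both measures in (2) are equal to $\rho^{m\te-1}R^{\te-1}\Delta(y)\Delta(y')\,d\rho\,dy\,dy'$. \qed

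\subsubsection{Two Laplacians}\label{lem-lap}
On $X_m$ we consider the operators
\begin{align*}
B_m&=\sum_i\big(r_i\partial_{r_i}^2+\te\,\partial_{r_i}\big),\\
W_{ij}&=r_ir_j(\partial_{r_i}-\partial_{r_j})^2-\te(r_i-r_j)(\partial_{r_i}-\partial_{r_j}),\\
D_m&=\sum_i\partial_{y_i}^2+2\te\sum_{i<j}\frac{\partial_{y_i}-\partial_{y_j}}{y_i-y_j}+2\sum_{i<j}\frac{W_{ij}}{(y_i-y_j)^2}.
\end{align*}
Let $\CP_m$ be the algebra generated by $1$ and the polynomials $\sum_iy_i^k$ and $\sum_ir_iy_i^k$, $k\ge0$. We give the degree $1$ to the variables $y,a$ and the degree $2$ to the variables $r,\rho$. The expansions at infinity used above give an inclusion
\begin{equation}\label{incl}
\CP_m\subset\C[\rho,a]\otimes\CP_{m-1},
\end{equation}
which preserves the degree.

\begin{lemma*}\
\begin{enumerate}
\item $D_m=\partial_a^2+2B_{m-1}+D_{m-1}$.
\item $B_m$ and $D_m$ preserve $\CP_m$ and lower the degree by two.
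\item $B_m$ and $D_m$ commute.
\end{enumerate}
\end{lemma*}

{\it Proof.} All these operators are affine functions of $\te$, while the map \eqref{cf} and the algebra $\CP_m$ do not depend on $\te$. So it is enough to prove (1) and (2) for $\te=\frac12$ and $\te=1$. Let $\mathbb K$ be $\R$ or $\C$ respectively, so that $\dim_\R\mathbb K=2\te$.

To a Hermitian matrix $Y$ over $\mathbb K$ and a vector $v\in\mathbb K^m$ in general position we attach the point of $X_m$ defined by $v^*(z-Y)^{-1}v=\sum r_i/(z-y_i)$. Thus the $y_i$ are the eigenvalues, and $r_i=|v_i|^2$ in an eigenbasis. On functions of $(y,r)$ the Euclidean Laplacian in $v$ is $4B_m$.

We claim that the Laplacian in $Y$, for the metric $\operatorname{tr}Y^2$, is $D_m$. By invariance we may compute at a diagonal $Y$. The diagonal entries contribute $\sum\partial_{y_i}^2$. An entry $Y_{ij}=\zeta\in\mathbb K$ contributes one half of the Laplacian in $\zeta$. It changes only $y_i,y_j,r_i,r_j$, and keeps $y_i+y_j$ and $r_i+r_j$ fixed. With $\eta=\zeta/(y_i-y_j)$, the increments of $y_i$ and $r_i$ are, up to $O(|\zeta|^3)$,
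\[
\frac{|\zeta|^2}{y_i-y_j}\qquad\text{and}\qquad 2\operatorname{Re}(\eta\,\bar v_iv_j)+|\eta|^2(r_j-r_i).
\]
This gives the $(i,j)$ terms of $D_m$.

Now take $v=\sqrt\rho\,e_1$ and write $Y=\left(\begin{smallmatrix}a&v'^*\\v'&Y'\end{smallmatrix}\right)$. By the formula for the inverse of a block matrix, the point $(y',r')$ in \eqref{cf} is the one attached to $(Y',v')$. Since $\operatorname{tr}Y^2=a^2+2|v'|^2+\operatorname{tr}Y'^2$, we obtain (1). By the first fundamental theorem of invariant theory, $\CP_m$ is the algebra of all polynomials in $(Y,v)$ invariant under the orthogonal or the unitary group. Both Laplacians preserve this algebra, which gives (2).

We prove (3) directly for all $\te$. Let $B$ be the sum of the $i$-th and $j$-th terms of $B_m$, and let $E=r_i\partial_{r_i}+r_j\partial_{r_j}$. Then
\[
W_{ij}=(r_i+r_j)B-E^2-(2\te-1)E .
\]
We have $[B,r_i+r_j]=2E+2\te$ and $BE=(E+1)B$. Hence $[B,W_{ij}]=0$, and (3) follows. \qed

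\subsubsection{Proof of Theorem \ref{thm-fact}}
Euler's integral for the Gamma function and \eqref{hankel} give $\sh(e^{-\tau r})=\tau^{-\te}e^{-r/\tau}$ for $\tau>0$. Differentiation in $t$ shows that
\[
e^{tB_1}e^{\sigma r}=(1-t\sigma)^{-\te}e^{\sigma r/(1-t\sigma)}
\]
as power series in $\sigma$. Put $t=1$, $\tau=1-\sigma$ and compare the coefficients. For polynomials $f$ we obtain the first of the formulas
\[
\sh(e^{-r}f)=e^{-r}(e^{B_1}f)(-r),\qquad F(e^{-a^2/2}f)=e^{-a^2/2}(e^{\partial_a^2/2}f)(-ia).
\]
The second is classical. Let $\gamma_m=\exp(-|y|^2/2-\sum r_i)$. By \eqref{ident} we have $\gamma_m=e^{-\rho-a^2/2}\gamma_{m-1}$. We claim that for $f\in\CP_m$
\begin{equation}\label{gauss}
\begin{aligned}
\CH_m(\gamma_mf)&=\gamma_m\cdot(e^{B_m}f)(y,-r),\\
\CF_m(\gamma_mf)&=\gamma_m\cdot(e^{D_m/2}f)(-iy,r).
\end{aligned}
\end{equation}
The exponential series are finite by Lemma \ref{lem-lap}(2). The first formula is immediate, and we prove the second by induction on $m$. The operator $D_{m-1}$ commutes with the substitution $r'\mapsto-r'$. So \eqref{rec}, \eqref{incl} and the induction hypothesis give
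\[
\CF_m(\gamma_mf)=\gamma_m\cdot\big(e^{\partial_a^2/2}e^{D_{m-1}/2}e^{B_{m-1}}f\big)(\rho,-ia,-iy',-r').
\]
By Lemma \ref{lem-lap}(1) and (3), the product of the three exponentials is $e^{D_m/2}$. By \eqref{cf}, the substitution $y\mapsto cy$ corresponds to $(\rho,a,y',r')\mapsto(\rho,ca,cy',c^2r')$. On polynomials this holds for all complex $c$, and $c=-i$ proves the claim.

If $f$ depends only on $y$, then $D_n$ acts on it as the operator $D$ of Appendix \ref{facts-dunkl}. Comparing \eqref{gauss} with \eqref{dunkl}, we get $\CF_n\iota\phi=\iota\sF\phi$ for $\phi=e^{-|y|^2/2}f$. Such functions are dense. \qed

\subsubsection{A set that carries the mass}\label{lem-mass}
Applying \eqref{cf} for $m=n,\dots,1$, we obtain coordinates $\rho_n,a_n,\dots,\rho_1,a_1$ on $X_n$. Let $K_b\subset X_n$ be the set where $|a_m|\le2^b$ and $2^{-b}\le\rho_m\le2^b$ for all $m$.

\begin{lemma*}\
\begin{enumerate}
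\item There is $b=\poly(\log N)$ such that, for every polynomial $f$ of degree at most $N$ in these coordinates, the part of $\gamma_nf$ outside $K_b$ has norm at most $\eps\|\gamma_nf\|$.
\item For each $m$, the map \eqref{cf}, the map $r\mapsto\log r$ on $X_m$, and their inverses are $\poly(b)$-tame on the image of $K_b$ in the corresponding coordinates.
\end{enumerate}
\end{lemma*}

{\it Proof.} (1) The measure $\gamma_n^2\,d\mu_n$ is the product of the measures $e^{-a_m^2}da_m$ and $\rho_m^{m\te-1}e^{-2\rho_m}d\rho_m$. So we can treat one variable at a time. By the three-term recurrences of Hermite and Laguerre polynomials, multiplication by $a_m$ or $\rho_m$ has norm $O(N+n\te)$ on polynomials of degree at most $N$. Chebyshev's inequality then disposes of large values.

For small $t=2\rho_m$, put $\alpha=m\te$. The orthonormal polynomials for the measure $t^{\alpha-1}e^{-t}dt/\Gamma(\alpha)$ are $((\alpha)_j/j!)^{1/2}\,{}_1F_1(-j;\alpha;t)$. For $j\le N$ and $t\le\delta\le\alpha/N$ their squares are at most $e^2(eN)^\alpha$. By the Cauchy--Schwarz inequality, the fraction of the squared norm carried by $t\le\delta$ is at most $e^2(N+1)(eN\delta)^\alpha/\Gamma(\alpha+1)$. This is small enough for $\delta=2^{-\poly(\log N)}$.

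(2) Iterating \eqref{ident}, we find on $X_m$
\[
\Delta(y)^2\prod_ir_i=\prod_{l\le m}\rho_l^{\,l},\qquad|y|^2=\sum_{l\le m}a_l^2+2\sum_{l<m}\rho_l,\qquad\sum_ir_i=\rho_m .
\]
On $K_b$ the last two identities bound $|y_i|$ and $r_i$ by $2^{\poly(b)}$. The first then bounds all $r_i$ and all gaps $y_i-y_{i+1}$ from below by $2^{-\poly(b)}$. By \eqref{ident}, bounds of this form persist on both sides of \eqref{cf} in a neighborhood of radius $2^{-\poly(b)}$. In either direction, the map \eqref{cf} consists of finding the roots of a polynomial whose roots are separated by such gaps, and of evaluating \eqref{res}, whose denominators are products of gaps. These operations take polynomial time, and their first two derivatives are bounded by $2^{\poly(b)}$. The assertion about the logarithm is clear. \qed

\subsubsection{Proof of Theorem \ref{thm-dunkl}}
The map $\iota$ adjoins $n$ copies of the normalized function $r^{(\te-1)/2}e^{-r}$. The integrals of its square over intervals are incomplete Gamma functions, so it is prepared to within $\eps$, at any sufficiently fine resolution, by the method of \cite{GR}. By Theorem \ref{thm-fact}, the inverse preparation removes these copies at the end. It remains to realize $\CF_n$ on the vectors $\iota\phi$, where $\phi\in\CS_L(C_n)$ is a unit vector.

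By \eqref{rec}, we have to do the following for $m=n,\dots,1$: make the change \eqref{cf} on $X_m$, apply $F$ in $a_m$, and apply $\CH_{m-1}$. After that we undo the $n$ changes \eqref{cf}. The operator $F$ is the dilation $a\mapsto a/2\pi$ followed by the transform of Proposition \ref{prop-elem}(2). The operator $\CH_{m-1}$ consists of the change $r\mapsto\log r$, the three factors of \eqref{hankel} in each variable, and the inverse change. The phase in \eqref{hankel} is computable by Stirling's series, and its derivative is $O(\te^{-1}+\log(2+\te+|\xi|))$. So we have $O(n^2)$ operations of the three kinds in Proposition \ref{prop-elem}.

Only the changes of variables impose a condition on their input. By Proposition \ref{prop-approx}(1), the vector $\iota\phi$ is within $\eps$ of $\gamma_nf$, where $f\in\CP_n$ has degree at most $N=2^{\poly(L)}$. We follow the latter vector through the exact operations. By \eqref{incl} and \eqref{gauss}, before and after each application of $F$ or $\CH_{m-1}$ it is the product of $\gamma_n$ and an element of
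\[
\C[\rho_n,a_n,\dots,\rho_m,a_m]\otimes\CP_{m-1}
\]
of degree at most $N$. All changes of variables take place at these moments. By Lemma \ref{lem-mass}, with one value $b=\poly(L)$ for all steps, the exact vector is then within $O(\eps)$ of a function supported in a set on which the change is $\poly(b)$-tame.

If the state of the circuit is within $\delta$ of the exact vector, its part on the cubes that miss this set has norm $O(\delta+\eps)$. So Proposition \ref{prop-elem} applies, and after the next operation the distance is $O(\delta+\eps)$. The final error is $2^{O(n^2)}\eps$. Each operation increases the number of digits per variable by at most $\poly(b)$, so the total size is $\poly(L)$. \qed

\section{Jack polynomials}\label{sect-jack}

\subsection{The Cayley transform}\label{thm-sign}
For $1\le k\le n$ we define a unitary map $T_k:L^2(A_n)\to L^2(C_n)$. It is multiplication by
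\[
\exp\Big(i\pi\big(1+\te(2k-1-n)\big)\sum_ju_j\Big),
\]
followed by the change of variables $y_j=\tan\pi u_j$. We denote the variables of the Dunkl transform by $\xi_1>\dots>\xi_n$.

\begin{theorem*}
The function $\sF T_k\Psi_\lm$ is supported in $\{\xi_k\ge0\}$ if $\lm_k\ge0$, and in $\{\xi_k\le0\}$ if $\lm_k<0$.
\end{theorem*}

\begin{remark}
For $n=1$ this is the correspondence between the Hardy spaces of the disc and of the half-plane. For the matrix values of $\te$, the relation between $K$-types on the Shilov boundary and the signature on the support of the Fourier transform goes back to M.~Kashiwara and M.~Vergne \cite{KV}. For general $\te$, the case $k=n$ is close to Macdonald's formula for the Laplace transform of Jack polynomials (see \cite{BF}, \cite{BR}). Our proof rests on the fact that in Section \ref{sect-dunkl} a rank one perturbation is just a translation of the coordinate $a$.
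\end{remark}

\subsection{Reading the signature}\label{prop-read}
\begin{proposition*}
Let $L$ exceed a suitable $\poly(\log N)$. There is a circuit of size $\poly(L,\log N)$ with the following property. For every unit vector $\sum\alpha_\lm\Psi_\lm\in\CJ_N$, it sends $\sum\alpha_\lm\pr_L\Psi_\lm\otimes|0\rangle$ to within $\eps$ of $\sum\alpha_\lm\pr_L\Psi_\lm\otimes|\lm\rangle$, with the work qubits restored.
\end{proposition*}

\subsection{Change of the coupling}\label{prop-path}
\begin{proposition*}
The scalar products $\langle\Psi_\lm^{\te'},\Psi_\lm^\te\rangle$ are real. If all $|\lm_j|\le N$, then $\|\partial_\te\Psi^\te_\lm\|\le\poly(\log N)$.
\end{proposition*}

\subsection{Proofs}
Until the end of the proof of Theorem \ref{thm-sign} we work in $L^2(C_n,\Delta^{2\te}dy)$. Let $\CA_k(c)$ be the closed subspace of those $\phi$ for which $\sF\phi$ is supported in $\{\xi_k\ge c\}$. We have $x_j=(1+iy_j)/(1-iy_j)$. Put
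\[
\om_\pm^s=\prod_j(1\mp iy_j)^{-s},
\]
with the principal branch in each factor. Since $1\pm iy_j=e^{\pm i\pi u_j}/\cos\pi u_j$, we find
\begin{equation}\label{Tk}
T_k\big(|\Delta(x)|^\te f\big)=\mathrm{const}\cdot\om_+^{1+\te(k-1)}\,\om_-^{\te(n-k)}f .
\end{equation}
In particular $\om_+^\nu$ is square integrable. The symmetric polynomials $g_m(x)$ are defined by $\prod_j(1-zx_j)^{-\te}=\sum_{m\ge0}g_mz^m$.

\subsubsection{Rank one perturbations}\label{lem-rank}
\begin{lemma*}
Multiplication by $\om_+^\te g_m$ preserves $\CA_k(c)$. For $k>1$, multiplication by $\om_-^\te\bar g_m$ maps $\CA_k(c)$ to $\CA_{k-1}(c)$.
\end{lemma*}

{\it Proof.} Let $a$ be the coordinate on $X_n$ from \eqref{cf}, and let $s\in\R$. Since $a=\sum r_iy_i/\sum r_i$, the operator $\iota^*e^{isa}\iota$ is multiplication by the function
\[
\beta_s(y)=\int e^{is\sum w_jy_j}\,d\varpi(w),
\]
where $\varpi$ is the probability measure on the simplex with density proportional to $\prod w_j^{\te-1}$. By \eqref{rec} we have $\CF_ne^{isa}=\tau_s\CF_n$, where $\tau_s$ moves a function along the flow $a\mapsto a+s$. Theorem \ref{thm-fact} and unitarity give $\iota^*\CF_n=\sF\iota^*$. Hence
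\[
\sF(\beta_s\phi)=\iota^*\tau_s\,\iota\,\sF\phi .
\]
We now use Proposition \ref{prop-cf}(1). For $s\ge0$ the flow increases $y_k$, so multiplication by $\beta_s$ preserves $\CA_k(c)$. For any $s$ the flow fixes $y'_{k-1}$, which separates $y_{k-1}$ from $y_k$. So the new $y_{k-1}$ exceeds the old $y_k$, and $\beta_s$ maps $\CA_k(c)$ to $\CA_{k-1}(c)$.

For $\sigma>0$, a product of $n$ Euler integrals gives
\[
\prod_j(\sigma\mp iy_j)^{-\te}=\frac1{\Gamma(n\te)}\int_0^\infty s^{n\te-1}e^{-\sigma s}\beta_{\pm s}(y)\,ds .
\]
Thus the function with the upper sign has the first of the two properties, and the one with the lower sign has the second. Put $\sigma=(1-z)/(1+z)$, where $-1<z<1$. The left side becomes $(1+z)^{n\te}\om_\pm^\te\prod_j(1-zx_j^{\pm1})^{-\te}$. We drop the scalar factor and take Taylor coefficients in $z$. This is legitimate because the series converges uniformly in $x$. \qed

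\subsubsection{A consequence of the Pieri rule}\label{lem-pieri}
Let $V_k$ be the span of the $P_\lm$ with $\lm_k\ge0$. Thus $V_n$ is the algebra of symmetric polynomials in $x$.

\begin{lemma*}
For $k<n$ we have $V_k\subset\sum_{m\ge0}\bar g_mV_{k+1}$.
\end{lemma*}

{\it Proof.} Let $\kappa$ be a signature with $\kappa_k\ge0$. We show that $P_\kappa$ lies in the right side by induction on $\sum_{i<n}|\kappa_i|$. If $\kappa_n\ge0$ we take $m=0$. Otherwise let $j\ge k$ be the number of nonnegative parts of $\kappa$, and put
\[
m=-\kappa_n,\qquad\lm=(\kappa_1,\dots,\kappa_j,0,\kappa_{j+1},\dots,\kappa_{n-1}).
\]
Then $P_\lm\in V_{k+1}$. By \eqref{pieri}, $P_\kappa$ occurs in $\bar g_mP_\lm$ with a nonzero coefficient. Every $P_{\kappa'}$ that occurs satisfies $0\le\kappa'_i\le\kappa_i$ for $i\le j$, and $\kappa_i\le\kappa'_i\le0$ for $j<i<n$. It also has $\sum\kappa'_i=\sum\kappa_i$. So for $\kappa'\ne\kappa$ the induction hypothesis applies. \qed

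\subsubsection{Proof of Theorem \ref{thm-sign}}
Fix an integer $M\ge n$ with $M\te\ge\nu$, and let $f\in V_n$. The products of $M$ of the polynomials $g_m$ span $V_n$. By Lemma \ref{lem-rank}, multiplication by the bounded function $\om_+^{M\te}f$ preserves $\CA_n(-\delta)$ for every $\delta>0$. By \eqref{dunkl2}, the distance from $e^{-\tau|y|^2/2}$ to $\CA_n(-\delta)$ tends to zero as $\tau\to0$. The same then holds for $\om_+^{M\te}f\,e^{-\tau|y|^2/2}$, and these functions converge in $L^2$ to $\om_+^{M\te}f$. Since $\delta$ is arbitrary, $\om_+^{M\te}V_n\subset\CA_n(0)$.

Let $\lm_k\ge0$. By Lemma \ref{lem-pieri}, $P_\lm$ is a sum of products of an element of $V_n$ and $n-k$ of the $\bar g_m$. The same is true of $fP_\lm$ for every $f\in V_n$. Applying Lemma \ref{lem-rank} $n-k$ times, we get
\[
\om_+^{M\te}\,\om_-^{\te(n-k)}fP_\lm\in\CA_k(0).
\]
This remains true for uniform limits of such $f$. Put $s=M\te-1-\te(k-1)\ge0$ and take $f=\prod_j(1+\tau x_j)^{-s}$ with $0<\tau<1$. We have $(1-iy_j)^{-1}=(1+x_j)/2$, so by \eqref{Tk}
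\[
\prod_j\Big(\frac{1+x_j}{1+\tau x_j}\Big)^{s}\cdot T_k\Psi_\lm\in\CA_k(0).
\]
The first factor is bounded by $2^{ns}$ and tends to $1$ as $\tau\to1$. Hence $T_k\Psi_\lm\in\CA_k(0)$, which is the first assertion.

Let $\lm_k<0$. Put $k'=n+1-k$ and $\lm'_j=-1-\lm_{n+1-j}$, so that $\lm'_{k'}\ge0$. By \eqref{Tk} and \eqref{shift}, the complex conjugate of $T_k\Psi_\lm$ is $T_{k'}\Psi_{\lm'}$, which lies in $\CA_{k'}(0)$. By \eqref{dunkl2}, conjugation reflects the support of the Dunkl transform. The $k'$-th largest coordinate of $-\xi$ is $-\xi_k$, and the second assertion follows. \qed

\subsubsection{Proof of Proposition \ref{prop-read}}
Let an integer $m$, with $|m|\le 2N$, be held in a register, and put $U=\sF\,T_k\,(x_1\cdots x_n)^{-m}$. This operator is a phase, followed by the change $y_j=\tan\pi u_j$, followed by $\sF$. A unit vector of $\CS_L(A_n)$ has norm at most $\eps$ on the set where some $u_j$ is within $2^{-\poly(L)}$ of $\pm\frac12$, and off this set the change is $\poly(L)$-tame. So by Section \ref{refine}, Proposition \ref{prop-elem} and Theorem \ref{thm-dunkl}, $U$ is realized on $\CS_L(A_n)$ by a circuit of size $\poly(L,\log N)$. We run this circuit, record the sign of the $k$-th coordinate in a new qubit, and run the circuit backwards.

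Write a unit vector of $\CJ_N$ as $\Psi_++\Psi_-$, according to whether $\lm_k\ge m$ or not. By \eqref{shift} and Theorem \ref{thm-sign}, $U\Psi_\pm$ is supported in $\{\pm\xi_k\ge0\}$. By Proposition \ref{prop-approx}(2), the circuit sends $\pr_L\Psi_\pm$ to within $O(\eps)$ of $U\Psi_\pm$. Hence the whole test produces
\[
\pr_L\Psi_+\otimes|1\rangle+\pr_L\Psi_-\otimes|0\rangle
\]
up to $O(\eps)$. Both $\Psi_\pm$ lie in $\CJ_N$, so the test can be repeated with the same $L$.

Let $N<2^p\le2N$. We choose each $m$ according to the earlier answers, as in a binary search. Then $p+1$ tests write down exactly the binary digits of $\lm_k+2^p$. We do this for every $k$. The total error is $O(n\eps\log N)$, and it remains to rescale $\eps$. \qed

\subsubsection{Proof of Theorem \ref{thm-ff}}
By Proposition \ref{prop-approx}, a unit vector of $\CS_L(A_n)$ is within $O(\eps)$ of both $\Psi$ and $\pr_{L_1}\Psi$ for some $\Psi\in\CJ_N$, where $\log N$ and $L_1$ are $\poly(L)$. We apply the circuit of Proposition \ref{prop-read}, multiply by the phase $e^{-itE_\lm}$ with $E_\lm$ from \eqref{energy}, and apply the inverse circuit. This realizes $e^{-itH_S}$.

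For the second system, $e^{-itH_M}=\sF^{-1}e^{-it|\xi|^2}\sF$, and $\sF^{-1}$ differs from $\sF$ by a reflection. We apply Theorem \ref{thm-dunkl} twice and Proposition \ref{prop-elem}(1) once. \qed

\subsubsection{Proof of Proposition \ref{prop-path}}
The involution $x\mapsto\bar x$ of the torus preserves $|\Delta|$ and conjugates every Laurent polynomial with real coefficients. So the scalar products in the statement, and those below, are real.

The map $\te\mapsto\Psi_\lm^\te$ is differentiable in $L^2(A_n)$. Put
\[
Z_{\kappa\lm}=\langle\Psi_\kappa,\partial_\te\Psi_\lm\rangle,\qquad S_{\kappa\lm}=\langle\Psi_\kappa,\log|\Delta|\cdot\Psi_\lm\rangle .
\]
The matrix $S$ is symmetric. The matrix $Z$ is antisymmetric, since the basis is orthonormal for every $\te$. By triangularity, $\partial_\te\Psi_\lm-\log|\Delta|\cdot\Psi_\lm$ lies in the span of the $\Psi_\kappa$ with $\kappa\le\lm$. Hence $Z_{\kappa\lm}=S_{\kappa\lm}$ unless $\kappa\le\lm$. For $\kappa<\lm$ we get $Z_{\kappa\lm}=-Z_{\lm\kappa}=-S_{\kappa\lm}$, and $Z_{\lm\lm}=0$. Therefore
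\[
\|\partial_\te\Psi_\lm\|\le\big\|\log|\Delta|\cdot\Psi_\lm\big\|\le\sum_{i<j}\big\|\log|x_i-x_j|\cdot\Psi_\lm\big\| .
\]
We split each integral at $|x_i-x_j|=\delta\le\frac12$. The square of the corresponding norm is $O\big((1+\delta\|\Psi_\lm\|_\infty^2)\log^2\delta\big)$. By Proposition \ref{prop-approx}(2) we can take $\delta=2^{-\poly(\log N)}$ with $\delta\|\Psi_\lm\|^2_\infty\le1$. \qed

\subsubsection{Proof of Theorem \ref{thm-jack}}
It is enough to realize $|\lm\rangle\mapsto\pr_L\Psi_\lm\otimes|\lm\rangle$, since the inverse of the circuit of Proposition \ref{prop-read} then erases $\lm$. While the register $|\lm\rangle$ is present, errors for different $\lm$ are orthogonal. So we may fix $\lm$.

For $\te=1$, put $\ell_j=\lm_j+\frac{n+1}2-j$. Then
\[
\Psi^1_\lm=i^{-n(n-1)/2}\det\big(e^{2\pi i\ell_ju_k}\big),
\]
and this state is prepared by the standard method for fermions (cf. \cite{AL}). Form the normalized sum $\sum_\sigma\operatorname{sgn}(\sigma)|\sigma\rangle|\sigma\ell\rangle$ over permutations, and erase $\sigma$ by sorting. Turn each $|\ell_j\rangle$ into a sampled plane wave, by the quantum Fourier transform and, for even $n$, the phase $e^{i\pi u}$. Finally sort the positions. By antisymmetry the positions are distinct and the sorting permutation is left in the fixed state proportional to $\sum_\sigma\operatorname{sgn}(\sigma)|\sigma\rangle$, which we unprepare. The sampling error is at most $2^{\poly(\log N)-L}$.

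The bounds in Propositions \ref{prop-approx}, \ref{prop-read} and \ref{prop-path} are uniform for couplings between $1$ and $\te$. So we can choose $1=\te_0,\te_1,\dots,\te_q=\te$, with $q=\poly(\log N)$ and independently of $\lm$, such that the consecutive vectors $\Psi_\lm^{\te_i}$ are at distance at most $\frac12$. Their scalar products are real, and hence greater than $\frac12$. By Appendix \ref{facts-aa}, we can pass from each vector to the next, with the correct phase and with error $\eps/q$, using $O(\log(q/\eps))$ NOT gates controlled by the projections onto these two vectors.

We have to implement these gates. In the exact procedure for one step, every intermediate state has the form $\Psi_\lm^{\te_i}\otimes\alpha+\Psi_\lm^{\te_{i+1}}\otimes\alpha'$, where $\alpha,\alpha'$ are vectors of the auxiliary qubit. Their norms are $O(\log(q/\eps))$, since each controlled gate changes one of them by a vector of norm at most $2$. So it is enough that our gates act correctly on these two functions.

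Let $\delta>0$. By the two parts of Proposition \ref{prop-approx}, there is $N_1\ge N$, with $\log N_1=\poly(\log N,\log\delta^{-1})$, such that every $\Psi_\lm^{\te_j}$ is within $\delta$ of every $\CJ_{N_1}^{\te_i}$. Take the circuit of Proposition \ref{prop-read} for $\te_i$, $N_1$ and the error $\delta$, with one value of $L$ for all $i$. Apply it, flip the auxiliary qubit if the signature found is equal to $\lm$, and apply the inverse circuit. On $\pr_L\CJ_{N_1}^{\te_i}$ this is, up to $O(\delta)$, the NOT gate controlled by the projection onto $\Psi_\lm^{\te_i}$. With $\delta=(\eps/q)^3$ the total error is $O(\eps)$, and the total size is $\poly(\log N)$. \qed

\appendix
\section{Known facts}\label{facts}

\subsection{The symmetric Dunkl transform}\label{facts-dunkl}
We refer to \cite{Du}, \cite{dJ}, \cite{R}. The Dunkl transform for the symmetric group with multiplicity $\te$, restricted to symmetric functions, is a unitary operator $\sF$ on $L^2(C_n,\Delta^{2\te}dy)$. Let
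\[
D=\sum_i\partial_{y_i}^2+2\te\sum_{i<j}\frac{\partial_{y_i}-\partial_{y_j}}{y_i-y_j}.
\]
On symmetric Schwartz functions $-D=\sF^{-1}|\xi|^2\sF$. Multiplication by $\Delta^\te$ carries $-D$ to $H_M$, and this defines the self-adjoint operator $H_M$. For a symmetric polynomial $f$ we have
\begin{equation}\label{dunkl}
\sF\big(e^{-|y|^2/2}f\big)(\xi)=e^{-|\xi|^2/2}\,(e^{D/2}f)(-i\xi).
\end{equation}
Moreover, $\sF^{-1}\phi(\xi)=\sF\phi(-\xi)$ and
\begin{equation}\label{dunkl2}
\sF\big(e^{-\tau|y|^2/2}\big)=\tau^{-n\nu/2}e^{-|\xi|^2/2\tau},\qquad\sF\bar\phi(\xi)=\overline{\sF\phi(-\xi)}.
\end{equation}
The operator $-D+|y|^2$ has an orthonormal basis of eigenfunctions $e^{-|y|^2/2}f$, with $f$ a symmetric polynomial. The eigenvalue is $2\deg f+n\nu$ (see \cite{BF}, \cite{R}).

\subsection{Jack polynomials}
We refer to \cite[Chapter VI]{M}, \cite{St}, \cite{BF}. The parameter $\alpha$ of these texts is $1/\te$. The polynomial $P_\lm$ is the monomial symmetric function of $\lm$ plus a combination of those of signatures $\kappa<\lm$ in the dominance order. Its coefficients are real rational functions of $\te$ with no poles for $\te>0$. For $\te=1$ it is the Schur polynomial. On the torus we have
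\begin{equation}\label{shift}
x_1\cdots x_n\,P_\lm=P_{(\lm_1+1,\dots,\lm_n+1)},\qquad\overline{P_\lm}=P_{(-\lm_n,\dots,-\lm_1)}.
\end{equation}
The $\Psi_\lm$ form an orthonormal basis of $L^2(A_n)$. They satisfy $H_S\Psi_\lm=E_\lm\Psi_\lm$ with
\begin{equation}\label{energy}
E_\lm=4\pi^2\sum_j\Big(\lm_j+\te\,\frac{n+1-2j}2\Big)^2,
\end{equation}
and this defines the self-adjoint operator $H_S$. By the Cauchy identity, the products $g_{m_1}\cdots g_{m_n}$ span the symmetric polynomials in $n$ variables. The Pieri rule for $g_m$, combined with \eqref{shift}, says that
\begin{equation}\label{pieri}
\bar g_mP_\lm=\sum_\kappa c_{\lm\kappa}P_\kappa,\qquad c_{\lm\kappa}>0,
\end{equation}
where the sum is over all $\kappa$ with $\lm_1\ge\kappa_1\ge\lm_2\ge\dots\ge\lm_n\ge\kappa_n$ and $\sum\kappa_j=\sum\lm_j-m$.

\subsection{Amplitude amplification}\label{facts-aa}
We use fixed-point amplitude amplification in the form given in \cite{GSLW}. Let $\psi,\psi'$ be unit vectors such that $\langle\psi',\psi\rangle$ is real and greater than $\frac12$. There is a circuit with one auxiliary qubit that sends $\psi\otimes|0\rangle$ to within $\eps$ of $\psi'\otimes|0\rangle$. It consists of $O(\log(1/\eps))$ gates. Each is either a gate on the auxiliary qubit, or a NOT on that qubit controlled by the projection onto $\psi$ or onto $\psi'$. The sequence of gates depends only on $\eps$.

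\end{document}
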